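# Two Length Scales of the High-Dimensional Loop Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The high-temperature expansion turns the Ising model into a measure on even subgraphs, the loop Ising model. Simulations on tori of dimension 5, 6 and 7 indicate that its small clusters follow Gaussian scaling and its large clusters follow complete-graph scaling. We prove these laws for the cluster sizes of the nearest-neighbor model in every dimension $d\ge5$. At criticality, the mean number of clusters of size about $s$ is of order $L^ds^{-d/2}+1$, and the $k$th largest cluster has size of order $L^{d/2}$ for each fixed $k$. We also determine the amplitude of the complete-graph term, which the simulations left open: it is $1/2$ in every dimension. Thus $(d/4-1+o(1))\ln L$ clusters are larger than $L^2$, and the sector containing no such cluster has probability $L^{1-d/4+o(1)}$. The estimates are uniform across the Gaussian and complete-graph scaling windows.

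## I. Introduction

Let $T$ be the nearest-neighbor torus of side $L$, with $V=L^d$ sites. The Ising model with coupling $K$ gives a spin configuration the weight $\exp(K\sum_{xy}\sigma_x\sigma_y)$. Expanding in $t=\tanh K$ gives the loop representation

$$\mathbb P(\eta)\propto t^{|\eta|}\,\mathbb 1(\text{every site has even degree in }\eta), \tag{1}$$

where $\eta$ is a set of bonds. The components of $\eta$ are the loop clusters, and the size of a cluster is its number of sites. We write $F_1\ge F_2\ge\cdots$ for the sizes and $N(s)$ for the number of clusters larger than $s$.

On the critical complete graph, Li, Zhou, Fang and Deng [1] found the cluster-number density $1/(2Vs)$, cut off at $s\sim V^{1/2}$. Xiao, Li, Zhou, Fang and Deng [2] then simulated tori with $d=5,6,7$ at the critical coupling $K_c$ of $\mathbb Z^d$. They proposed the density

$$n(s,L)\sim n_0\,s^{-1-d/2}\,\tilde n_0(s/L^2)+n_1\,L^{-d}s^{-1}\,\tilde n_1(s/L^{d/2}), \tag{2}$$

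with undetermined constants $n_0,n_1$. They also reported $F_1,F_2\sim L^{d/2}$, $N(L^2)\sim\ln L$ and $\mathbb P(F_1\le L^2)\sim L^{1-d/4}$.

The closest rigorous work concerns other observables. Duminil-Copin and Panis [3] bounded the near-critical two-point function on $\mathbb Z^d$. Liu, Panis and Slade [4] established its plateau on the torus just below $K_c$. Van Engelenburg, Garban, Panis and Severo [5] found the one-arm exponent $d-2$ of the double random current on $\mathbb Z^d$, a model that dominates the loop model. We know of no earlier proof of the laws proposed in [2].

Throughout, $d\ge5$, $L$ is even and large, and

$$K_c/2\le K\le K_c+\lambda V^{-1/2}$$

with $\lambda\ge0$ fixed. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend on $d$, $\lambda$ and any parameter declared fixed. The upper length scale is the torus susceptibility $\chi=\chi(K)$. By Lemma 1 below, it is of order $\min\{L^{d/2},(K_c-K)_+^{-1}\}$.

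**Theorem 1 (two length scales).** There is $b>1$ such that, for $1\le s\le\chi$,
$$\mathbb E\,[N(s/b)-N(bs)]\asymp Vs^{-d/2}+1 .$$

This is Eq. (2), averaged over $[s/b,bs]$. The next theorem gives $n_1=1/2$ as an average over logarithmic scales.

**Theorem 2 (amplitude).** For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for $L^2\le s\le\chi$,
$$\big|\mathbb E N(s)-\tfrac12\ln(\chi/s)\big|\le\varepsilon\ln(\chi/s)+C_\varepsilon .$$

**Theorem 3 (largest clusters).** Fix $k\ge1$ and $\varepsilon>0$. For $L^2\le s\le\chi$,
$$(s/\chi)^{1/2+\varepsilon}\lesssim\mathbb P(F_k\le s)\lesssim(s/\chi)^{1/2-\varepsilon}.$$
Moreover, $\mathbb P(F_1>y\chi)\lesssim y^{-k}(1+V\chi^{-d/2})$ for $y\ge1$.

Table I lists the consequences in the window $|K-K_c|\le\lambda L^{-d/2}$. In the wider window $K_c-K\asymp L^{-2}$, the same theorems leave only the Gaussian term of Eq. (2) and give $\mathbb EF_1\asymp L^2$.

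| Quantity | Simulations [2], $d=5,6,7$ | Proved here, all $d\ge5$ |
|---|---|---|
| Cluster-number density | Eq. (2) | Theorem 1, and $n_1=1/2$ |
| Largest clusters | $F_1,F_2\sim L^{d/2}$ | $\mathbb EF_k\asymp L^{d/2}$ for every $k$ |
| $N(L^2)$ | of order $\ln L$ | $N(L^2)/\ln L\to d/4-1$ in probability |
| $\mathbb P(F_1\le L^2)$ | $\sim L^{1-d/4}$ | $L^{1-d/4+o(1)}$ |

*Table I. Loop clusters in the critical window.*

The proofs split the clusters into cycles. Gaussian bounds on cycle lengths pass to clusters through a branching argument. We then compute the high moments of the cycle lengths asymptotically, and a Poisson approximation with multiplicative error handles the rare sector.

Several ideas are borrowed. The path weights are a version of Aizenman's random-walk representation [6]. Lemma 5 adapts the mixing argument of Aizenman and Duminil-Copin [7], which Panis [8] used for the amplitude of the susceptibility. Lemma 7 uses a disagreement argument in the spirit of van den Berg [9]. The value $1/2$ is the one expected for unoriented loop soups [10].

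Section II sets up the tools, Sec. III proves the theorems, and Sec. IV discusses what remains open.

## II. Method and Observable

### A. Spin correlations

Write $G(x,y)=G(x-y)=\langle\sigma_x\sigma_y\rangle$, with Fourier transform $\hat G(\kappa)\ge0$ and $\chi=\hat G(0)$. Let $|x|$ be the sup-distance to the origin and $\|x\|=\max(1,|x|)$.

We use the Griffiths, FKG and GHS inequalities [11] and the following classical facts.

- *Gaussian inequality* [12]: a $2j$-point function is at most the sum over pairings of products of $G$.
- *Tree bound* [6]: $|U_4(x_1,\dots,x_4)|\le2\sum_z\prod_iG(x_i,z)$, where $U_4$ is the fourth cumulant.
- *Monotonicity* [13]: $G(x)$ is nonincreasing in each $|x_i|\in[0,L/2]$.
- *Infrared bound* [14]: $\hat G(\kappa)\lesssim|\kappa|^{-2}$ for $\kappa\neq0$.

For even monomials $\sigma_B,\sigma_{B'}$ of bounded degree, [15, Cor. 4.3.3] and the Gaussian inequality give

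$$0\le\langle\sigma_B;\sigma_{B'}\rangle\lesssim\sum G(x,y)G(x',y'), \tag{3}$$

summed over distinct factors $x,x'$ of $\sigma_B$ and $y,y'$ of $\sigma_{B'}$. Since $\hat G\le\chi$, the infrared bound gives

$$\sum_xG(x)^2\lesssim1+\frac{\chi^2}V,\qquad \frac1V\sum_\kappa\hat G(\kappa)^j\lesssim\frac{\chi^j}V+\chi^{j-d/2}\quad(j>d/2). \tag{4}$$

For $u\ge2/K_c$, put $K_u=K_c-1/u$ and let $G_u$ be the torus two-point function at $K_u$. We need three results specific to $d>4$.

1. On $\mathbb Z^d$, the two-point function at $K_u$ is at most $C\|x\|^{2-d}e^{-c|x|/\sqrt u}$ [3].
2. $G_u$ is at most the periodization of that two-point function, and $\chi(K_c)\gtrsim V^{1/2}$ [4].
3. On $\mathbb Z^d$, the magnetization at $K_c$ in a field $h>0$ is at most $Ch^{1/3}$ [16].

Summing the first two gives

$$G_u(x)\lesssim\|x\|^{2-d}e^{-c|x|/\sqrt u}+u/V, \tag{5}$$

$$\sum_{|x|\ge R}G_u(x)\lesssim ue^{-cR/\sqrt u},\qquad (G_u*G_u)(x)\lesssim\|x\|^{4-d}+u^2/V. \tag{6}$$

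The next lemma is auxiliary, and we claim no novelty for it. Covers of log-supermodular models were compared by Ruozzi [17], the extrapolation in $K$ follows [16], and the last step appears in [18].

**Lemma 1.** $\chi\asymp\min\{V^{1/2},(K_c-K)_+^{-1}\}$. In particular, $\sum_xG(x)^2\lesssim1$.

*Proof.* The Gaussian inequality gives $\partial_K\chi\le2d\chi^2$. Hence $1/\chi(K)\le1/\chi(K_c)+2d(K_c-K)_+$, which is the lower bound. By Eq. (6), it remains to prove $\chi\lesssim V^{1/2}$ at $K_c+\delta$, where $\delta=\lambda V^{-1/2}$.

We first compare the magnetization per site $\mu(K,h)$ of a rectangular torus with that of the torus with one period doubled. Let $\sigma_x,\sigma'_x$ be the two spins above $x$, and let $A=\{x:\sigma_x=\sigma'_x\}$. Given $A$, the spins on $A$ form an Ising model with coupling $2K$ and field $2h$. Those on $A^c$ form an independent zero-field model with couplings $\pm2K$, negative along a seam.

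Making all signs positive gives two independent copies of the original torus. The weight of $A$ is then a product of two ferromagnetic partition functions. Both are log-supermodular: adding a site multiplies a partition function by the mean of $2\cosh(\text{local field})$, and this mean increases with the set by Griffiths' inequalities. So the law of $A$ satisfies FKG.

Restoring the signs multiplies the weight by the Fortuin–Kasteleyn probability that no open cycle in $A^c$ has an odd number of negative bonds. This factor increases with $A$, and so does the conditional mean of $(\sigma_x+\sigma_x')/2$. Doubling a period therefore cannot decrease $\mu$. Iterating and using the third input gives $\mu(K_c,h)\lesssim h^{1/3}$ on $T$.

Next, GHS gives $\partial_K\mu\le2d\mu\,\partial_h\mu$. Let $\mu_0=\mu(K_c+\delta,h)$. The function $v\mapsto\mu(K_c+\delta-v,\,h+2dv\mu_0)$ has nonnegative derivative wherever it is below $\mu_0$, so it stays at least $\mu_0$. Taking $v=\delta$ gives $\mu_0\lesssim h^{1/3}+\delta^{1/2}$. At $h=V^{-3/4}$ we obtain

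$$\tfrac12h^2V\chi\le\langle e^{h\sum_x\sigma_x}\rangle=\exp\Big(V\int_0^h\mu\,dh'\Big)\lesssim1 .\qquad\square$$

### B. Cycles and paths

Replace each site by a path of $2d$ *ports*, ordered in the same way at every site, and attach one bond to each port. Call the edges of these paths *links* and give them weight 1. The resulting graph $\hat T$ has maximal degree three.

Even subgraphs of $T$ and $\hat T$ are in bijection, and those of $\hat T$ are vertex-disjoint unions of cycles. A loop cluster with more than one site is thus a union of cycles chained through shared sites. The length $|\gamma|$ of a path or cycle is its number of bonds.

For $H\subset\hat T$, let $Z_H=\sum_{\eta\subset H\text{ even}}t^{|\eta|}$, with probability measure $\mathbb P_H$. Contracting the links of $H$ gives an Ising model. Its two-point function $G_H(p,q)$ is the weight of subgraphs with odd vertices $p,q$, divided by $Z_H$.

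As arguments of $G$, ports and edges stand for one of their sites. The choice costs only a constant, because $G(x,y)\ge tG(x,y')$ for neighbors $y,y'$. Griffiths' inequality gives $G_H\le G$.

Adding an edge $e=(e^-,e^+)$ of weight $t_e\in\{t,1\}$ multiplies $Z_H$ by $1+t_eG_H(e^-,e^+)\le2$. By the Gaussian inequality,

$$0\le G_{H+e}(p,q)-G_H(p,q)=\frac{t_e\langle\sigma_p\sigma_q;\sigma_{e^-}\sigma_{e^+}\rangle_H}{1+t_eG_H(e^-,e^+)}\lesssim G(p,e)G(e,q). \tag{7}$$

For a cycle or a disjoint union of paths $\gamma$, define

$$\rho_H(\gamma)=t^{|\gamma|}Z_{H\setminus\gamma}/Z_H,$$

where $H\setminus\gamma$ deletes the vertices of $\gamma$. We drop the subscript when $H=\hat T$. For a cycle, $\rho_H(\gamma)$ is the probability that it occurs, and the rest of $\eta$ then has law $\mathbb P_{H\setminus\gamma}$. Our main observable is

$$\nu_K(I)=\sum_{\text{cycles }\gamma:\ |\gamma|\in I}\rho(\gamma),$$

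the mean number of cycles with length in $I$. We record three properties.

*Path sums.* Since degrees are at most three,

$$\sum_{\gamma:p\to q}\rho_H(\gamma)\le G_H(p,q),\qquad \rho_H(\gamma\cup\gamma')=\rho_H(\gamma)\rho_{H\setminus\gamma}(\gamma'). \tag{8}$$

The inequality is an equality if $p\ne q$ both have degree at most two in $H$. By Eq. (8), disjoint paths with prescribed ends have total weight at most the product of the corresponding $G$'s. If a path from $p$ to $q$ must visit the site $z$, cutting it there replaces its factor by $CG(p,z)G(z,q)$.

*Change of coupling.* If $K_c/2\le K'\le K$ and every component of $\gamma$ contains a bond, then

$$\big|\ln\rho_{H,K}(\gamma)-\ln\rho_{H,K'}(\gamma)\big|\lesssim(K-K')|\gamma|. \tag{9}$$

Indeed, $t\partial_t\ln\rho_H=|\gamma|-\sum_f[\mathbb P_H(f\in\eta)-\mathbb P_{H\setminus\gamma}(f\in\eta)]$, summed over bonds $f$. Here $\mathbb P_H(f\in\eta)=tg/(1+tg)$ with $g=G_{H-f}(f^-,f^+)$. By Eq. (7), deleting an edge $e$ changes this probability by $O(G(e,f)^2)$, which is summable over $f$. Only $O(|\gamma|)$ edges are deleted, so Eq. (9) follows. The same estimate bounds the covariance of two bonds and gives

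$$\operatorname{Var}|\eta|\lesssim V. \tag{10}$$

*Connectivity.* The configuration $\eta$ is the odd part of a sourceless random current. The switching lemma [6, 19] therefore gives

$$\mathbb P_H(p,q\text{ are joined by edges of }\eta\text{ and links of }H)\le G(p,q)^2. \tag{11}$$

For subgraphs $H'\subset H$ of $T$, its nested version [19] gives the same bound for a connection inside $H'$ by the union of independent samples of $\mathbb P_H$ and $\mathbb P_{H'}$.

## III. Results

### A. The sizes of loop clusters

Put $\psi(u)=u^{1-d/2}+u/V$ and $\bar u=\min(u,\chi)$, and fix $k\ge d$. For every $H\subset\hat T$, bond $e$ and $1\le u\le\infty$, we claim

$$\sum_{\text{cycles }\gamma\ni e,\ |\gamma|\le u}\rho_H(\gamma)|\gamma|^k\lesssim\bar u^k\psi(\bar u). \tag{12}$$

Mark $k$ further bonds of the cycle and remove all $k+1$ marked bonds. By Eq. (8), the remaining paths give

$$\sum_{\gamma\ni e}\rho_H(\gamma)\binom{|\gamma|-1}{k}\le\frac{(2d)^k}V\sum_\kappa\hat G(\kappa)^{k+1}.$$

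With Eq. (4), this proves the claim for $u\ge\chi$. For $u<\chi$, first lower the coupling to $\min(K,K_{\max(u,2/K_c)})$. This costs a constant by Eq. (9) and makes the susceptibility $O(u)$.

We now pass from cycles to clusters. Let $X$ be the number of ports joined to a given port by edges of $\eta$ and links of $H$. If $H$ contains all links, $X$ is $2d$ times the cluster size. Let $Y=X$ if no cycle in this component is longer than $u$, and $Y=0$ otherwise.

**Lemma 2.** Uniformly in $H$ and the port, $\mathbb E_HY^k\lesssim\bar u^k\psi(\bar u)$.

*Proof.* Explore the component recursively. At a port $p$, reveal the cycle $\gamma$ through $p$ and delete its vertex set $S$. If there is no such cycle, take $S=\{p\}$ and $|\gamma|=0$. At most $2|S|$ remaining ports are linked to $S$. These are the children, and we explore them one after another in the current graph.

At each stage the unexplored configuration has law $\mathbb P_{H'}$, where $H'$ is the current graph. Let $Y_i$ be the value of $Y$ for the exploration started at child $i$, with $Y_i=0$ if that child has already been deleted. Then

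$$Y^j-\sum_iY_i^j\le\mathbb 1(|\gamma|\le u)\Big[\Big(|S|+\sum_iY_i\Big)^j-\sum_iY_i^j\Big]. \tag{13}$$

The left side, summed over all nodes of the exploration, telescopes to the root's $Y^j$. The mean number of nodes is at most $\mathbb E_HX\lesssim1$, by Eq. (11).

Let $M_j=\sup\mathbb E_HY^j$ and $m_j=\sup\mathbb E_H[|S|^j;|\gamma|\le u]$, with suprema over graphs and ports. Expand the right side of Eq. (13), and take conditional expectations from the last child backwards. For $j\ge2$ this gives

$$M_j\lesssim\sum m_{j_0+r}\,M_{j_1}\cdots M_{j_r},$$

summed over $r\ge0$ and $j_0+\dots+j_r=j$, with $j_0\ge0$ and $1\le j_1,\dots,j_r<j$.

Define $A\ge1$ by $A^{k-1}=\bar u^k\psi(\bar u)$. We have $m_1,M_1\lesssim1$, and $m_k\lesssim A^{k-1}$ by Eq. (12). Hölder's inequality gives $m_j\lesssim A^{j-1}$ for $j\le k$. Since $(j_0+r-1)+\sum_{i\ge1}(j_i-1)=j-1$, induction gives $M_j\lesssim A^{j-1}$. $\square$

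Markov's inequality now gives, for $1\le s\le\chi$ and $y\ge1$,

$$\mathbb P_H(s<X\le2s)\lesssim\psi(s),\qquad\mathbb P_H(X>y\chi)\lesssim y^{-k}\psi(\chi).$$

Counting each cluster through its sites proves the upper bound of Theorem 1, for any fixed $b$, and the last statement of Theorem 3. Summing over dyadic scales gives

$$\mathbb P_H(X>s)\lesssim s^{1-d/2}+\chi/V\lesssim\chi/V\qquad(L^2\le s\le\chi). \tag{14}$$

### B. The cluster-number density

**Lemma 3.** There is $b_0$ such that $\nu_{K_u}([u/b_0,b_0u])\gtrsim1+Vu^{-d/2}$ for $b_0\le u\le V^{1/2}/b_0$.

*Proof.* Work at $K_u$, where $\chi\asymp u$. Put $R=\min(\sqrt u,L)$ and $Q=u^2/R^d\asymp u\psi(u)$. We choose constants $\varepsilon$, $n$, $\varepsilon'$ and $b_0$, in this order.

By Eqs. (5) and (6), for small $\varepsilon$ and large $C$ the region $\varepsilon R\le|x|\le C\sqrt u$ carries at least half of $\chi$. It contains $O(R^d)$ sites. The Cauchy–Schwarz inequality and Eq. (5) give

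$$\sum_{|x|\ge\varepsilon R}G(x)^2\gtrsim Q,\qquad\max_{|x|\ge\varepsilon R/2}G(x)\lesssim u/R^d. \tag{15}$$

Let $w=(n,0,\dots,0)$ and $f(z)=G(z)G(z-w)$. By the tree bound,

$$D(x):=\langle\sigma_0\sigma_w;\sigma_x\sigma_{x+w}\rangle\ge G(x)^2-2\sum_zf(z)f(z-x).$$

The subtracted term, summed over $|x|\ge\varepsilon R$, is at most

$$4\sum_zf(z)\sum_{|z|\ge\varepsilon R/2}f(z)\lesssim(n^{4-d}+u^2/V)\,Q .$$

Hence $\sum_{|x|\ge\varepsilon R}D(x)\gtrsim Q$ when $n$ and $b_0$ are large.

Fix a path $\gamma_0$ of length $n$ in $\hat T$ from site $0$ to site $w$, and let $\gamma_x$ be its translate by $x$. Consider subgraphs whose odd vertices are the four ends of these paths. Their normalized weight is $\langle\sigma_0\sigma_w\sigma_x\sigma_{x+w}\rangle$. Those that do not connect the two pairs of ends have weight at most $G(w)^2$, as one sees by conditioning on the component of the first pair. The others therefore have weight at least $D(x)$.

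Take their symmetric difference with $\gamma_0\cup\gamma_x$. This map is injective, produces an even subgraph, and preserves a path from $\gamma_0$ to $\gamma_x$. That path lies on a single cycle. So some cycle meets both $\gamma_0$ and $\gamma_x$ with probability at least $t^{2n}D(x)$.

Let $P(\gamma)\le|\gamma|^2$ count the pairs of sites of $\gamma$ at distance at least $\varepsilon R/2$. Summing over $x$ and over translations gives $\sum_\gamma\rho(\gamma)P(\gamma)\gtrsim VQ$.

By Eqs. (9), (11) and (15), cycles shorter than $v=\varepsilon'u$ contribute at most

$$CV\sum_{|x|\ge\varepsilon R/2}G_v(x)^2\lesssim Vv\,u/R^d=\varepsilon'VQ .$$

By Eq. (12), cycles longer than $u/\varepsilon'$ contribute $O(\varepsilon'^{\,d-1}VQ)$. For small $\varepsilon'$ the intermediate cycles contribute $\gtrsim VQ$. Their mean number is thus $\gtrsim VQ/u^2=V/R^d$. $\square$

*Proof of the lower bound in Theorem 1.* For bounded $s$, isolated sites suffice, since they have density at least $2^{-2d}$.

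Otherwise take $u=cs$. By Lemma 1, a small enough $c$ ensures $K_u\le K$ and $u\le V^{1/2}/b_0$. Equation (9) transfers Lemma 3 from $K_u$ to $K$. Given that a cycle $\gamma$ occurs, its cluster has mean size $O(|\gamma|)$ by Eq. (11). With probability at least $1/2$, that size therefore lies in $[|\gamma|/d,C|\gamma|]$. A cluster of size $O(s)$ contains only $O(1)$ cycles of length $\gtrsim s$, so the bound follows. $\square$

Beyond the scale $L^2$, counting clusters is the same as counting cycles, up to a bounded error.

**Lemma 4.** $\mathbb EN(s)=\nu_K((s,\infty))+O(1)$ for $L^2\le s\le\chi$.

*Proof.* Call a cycle long if $|\gamma|>s$. The two counts differ for three reasons.

First, a cluster larger than $s$ may contain no long cycle. By Lemma 2, the mean number of these is $O(V\psi(s)/s)=O(1)$.

Second, a long cycle may lie in a cluster of size at most $s$. Its length is then at most $ds$, and Eq. (12) gives the same bound.

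Third, two long cycles may share a cluster. By Eqs. (8) and (11), the mean number of such pairs is at most a constant times

$$\sum_{\gamma\text{ long}}\rho(\gamma)\sum_{\gamma'\text{ long}}\rho_{\hat T\setminus\gamma}(\gamma')\sum_{y\in\gamma,\,z\in\gamma'}G(y,z)^2 .$$

Applying Eq. (14) twice bounds this by $CV(\chi/V)^2\lesssim1$. $\square$

### C. The amplitude of the complete-graph term

In Lemma 5 and Proposition 6 we let $L\to\infty$ with $K=K_u$ and

$$L^2\ll u\ll V^{1/2}, \tag{16}$$

so that $\chi\asymp u$. For fixed small $\theta>0$, call two sites *separated* if every coordinate of their difference has absolute value in $[\theta L,(\frac12-\theta)L]$.

**Lemma 5.** Fix $\theta$ and $r$. The following hold uniformly over separated $x,y$.

(a) $G(x,y)=(1+o(1))\chi/V$.

(b) Let $O,O'$ be odd functions, bounded by one, of the spins within distance $r$ of $x$ and $y$ respectively. Then
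$$\langle OO'\rangle=\big(\alpha(O)\alpha(O')+o(1)\big)\,\chi/V .$$
The numbers $\alpha$ may depend on $L$. They are bounded in terms of $r$ and are invariant under translating a function together with its center.

*Proof.* (a) By monotonicity, $G(x-y)$ lies between the averages of $G$ over two cubes of side $\lfloor\theta L/2\rfloor$. Each average differs from $\chi/V$ by at most

$$\frac CV\sum_{\kappa\ne0}|\kappa|^{-2}\prod_i(1+\theta L|\kappa_i|)^{-1}=O_\theta(L^{2-d})=o(\chi/V).$$

(b) By linearity we may take $O=\sigma_A$ and $O'=\sigma_{A'}$, with $|A|,|A'|$ odd. Put $B_1=A\triangle\{x\}$, $B_2=A'\triangle\{y\}$ and $B=B_1\cup B_2$. Griffiths' inequality gives $\langle\sigma_{B_i}\rangle\gtrsim1$.

Let $\mathbf Z^{S,S'}$ be the measure on pairs of random currents with sources $S,S'$, normalized to have mass $\langle\sigma_S\rangle\langle\sigma_{S'}\rangle$. Connections refer to the sum of the two currents. Let $\mathcal F_B$ be the event that every cluster contains an even number of points of $B$. The switching lemma says that, on $\mathcal F_B$, both source sets may be replaced by their symmetric difference with $B$.

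Let $\mathbf P$ be $\mathbf Z^{xy,\emptyset}$ normalized to a probability. By [7, Prop. A.3],

$$\mathbf P(x\leftrightarrow w)=\frac{G(x,w)G(w,y)}{G(x,y)},$$
$$\mathbf P(x\leftrightarrow w,\ x\leftrightarrow w')\le\frac{G(x,w)G(w,w')G(w',y)+G(x,w')G(w',w)G(w,y)}{G(x,y)}.$$

*Step 1: a concentrated variable.* Fix a large $J$. Constants below do not depend on $J$. Put $r_j=J^j$ and $\chi_\ell=\sum_{|w|\le\ell}G(w)$. For fixed large $\ell$ we have $\chi_\ell\asymp\ell^2$. The upper bound is Eq. (5), and the lower bound follows from $G\ge G_{c\ell^2}$, Lemma 1 and Eq. (6). Define

$$f(w)=\frac1J\sum_{j=1}^J\frac{\mathbb 1(|w|\le r_j)}{\chi_{r_j}},\qquad Y=\sum_wf(w-x)\,\mathbb 1(x\leftrightarrow w).$$

Then $\sum_wf(w)G(w)=1$ and $\max f\lesssim J^{-2}$. Part (a) gives $\mathbf EY=1+o(1)$ and

$$\mathbf EY^2\le\frac{2+o(1)}{J^2}\sum_{i,j}T_{ij},\qquad T_{ij}=\sum_{|w|\le r_i,\,|w'|\le r_j}\frac{G(w)G(w-w')}{\chi_{r_i}\chi_{r_j}} .$$

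By Eqs. (5) and (6), $T_{ii}\lesssim1$. For $i<j$, they give $T_{ij}\le\chi_{r_i+r_j}/\chi_{r_j}\le1+O(1/J)$ and $T_{ji}\lesssim r_i^2/r_j^2\le J^{-2}$. Therefore $\mathbf E|Y-1|\lesssim J^{-1/2}+o(1)$. Since switching gives $\mathbf Z^{xy,\emptyset}[\mathcal F_B]=\langle\sigma_A\sigma_{A'}\rangle\langle\sigma_B\rangle$,

$$\langle\sigma_A\sigma_{A'}\rangle\langle\sigma_B\rangle=\sum_wf(w-x)\,\mathbf Z^{xy,\emptyset}[\mathcal F_B,\ x\leftrightarrow w]+O\big(J^{-1/2}+o(1)\big)\frac\chi V . \tag{17}$$

*Step 2: switching at $w$.* Switch by $B$ and then by $\{x\}\triangle\{w\}$. This gives

$$\mathbf Z^{xy,\emptyset}[\mathcal F_B,\ x\leftrightarrow w]=\mathbf Z^{S,S'}[x\leftrightarrow w],$$

with $S=B\triangle\{y\}\triangle\{w\}$ and $S'=B\triangle\{x\}\triangle\{w\}$.

On the complementary event, the cluster of $w$ misses $x$. By parity it then contains an odd subset $B'$ of $B$ and misses $y$. Condition on this cluster. Outside it, the currents have sources $(B\setminus B')\triangle\{y\}$ and $(B\setminus B')\triangle\{x\}$. One of these two sets has an odd number of points near each of $x$ and $y$. The outside weight is thus at most $C\chi/V$ times the sourceless one, by the Griffiths and Gaussian inequalities. Summing over the cluster gives

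$$\mathbf Z^{S,S'}[x\not\leftrightarrow w]\lesssim\frac\chi V\sum_{B'\subset B\text{ odd}}\langle\sigma_{B'}\sigma_w\rangle^2\lesssim\big(G(x,w)^2+o(1)\big)\frac\chi V .$$

The total mass of $\mathbf Z^{S,S'}$ is $\langle\sigma_{B_1}\sigma_w\sigma_{A'}\rangle\langle\sigma_A\sigma_w\sigma_{B_2}\rangle$. By Eq. (3), up to an error of the same form it equals

$$\langle\sigma_{B_1}\rangle\langle\sigma_{B_2}\rangle\langle\sigma_A\sigma_w\rangle\langle\sigma_w\sigma_{A'}\rangle .$$

Also $\sum_wf(w)G(w)^2\lesssim J^{-2}$ and $\langle\sigma_B\rangle=\langle\sigma_{B_1}\rangle\langle\sigma_{B_2}\rangle+o(1)$. So Eq. (17) becomes

$$\langle\sigma_A\sigma_{A'}\rangle=\sum_wf(w-x)\langle\sigma_A\sigma_w\rangle\langle\sigma_w\sigma_{A'}\rangle+O\big(J^{-1/2}+o(1)\big)\frac\chi V. \tag{18}$$

*Step 3.* Define $\alpha(\sigma_A)=\sum_wf(w-x)\langle\sigma_A\sigma_w\rangle$, which is $O(1)$. Apply Eq. (18) to the sets $A'$ and $\{w\}$, and use part (a). This gives

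$$\langle\sigma_w\sigma_{A'}\rangle=\big(\alpha(\sigma_{A'})+O(J^{-1/2})+o(1)\big)\chi/V .$$

Insert this in Eq. (18) and let $J\to\infty$ slowly with $L$. $\square$

**Proposition 6.** Under condition (16), there are numbers $a=a_L\asymp1$ such that, for every fixed $k\ge d+2$,
$$\sum_{\text{cycles }\gamma}\rho(\gamma)|\gamma|^k=\Big(\frac{(k-1)!}2+o(1)\Big)(a\chi)^k .$$

*Proof.* Fix a large $n$ and a small $\theta$. Constants in $\lesssim$ and $O(\cdot)$ do not depend on them. A *segment* $\xi$ is an oriented path in $\hat T$ with $n<|\xi|\le2n$ whose first and last edges are bonds. Let $\xi^\circ$ be its set of interior vertices.

Take disjoint segments $\boldsymbol\xi=(\xi_1,\dots,\xi_k)$, with $\xi_i$ running from $p_i$ to $q_i$. Put

$$H=\hat T\setminus\bigcup_i\xi_i^\circ,\qquad\omega(\boldsymbol\xi)=t^{\sum_i|\xi_i|}Z_H/Z_{\hat T}.$$

Let $W(\boldsymbol\xi)$ be the total $\rho_H$-weight of disjoint paths from $q_i$ to $p_{i+1}$, with indices taken cyclically.

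Then $\mathcal S=\sum\omega W$ counts cycles with $k$ marked segments in cyclic order. There are two orientations and $n^k$ choices of lengths, and one cyclic order out of $(k-1)!$ is prescribed. Hence

$$\mathcal S=\frac{2n^k}{(k-1)!}\sum_\gamma\rho(\gamma)\big(|\gamma|^k+O(n|\gamma|^{k-1})\big). \tag{19}$$

By Eq. (12), the error term is $o(\chi^k)$.

Deleting the $2k$ ends of the segments changes $Z_H$ by a bounded factor. By Eqs. (8) and (9), the sum of $\omega$ over tuples with given ends is therefore at most $C\prod_ig(p_i-q_i)$, where $g(x)=G_n(x)\mathbb 1(|x|\le2n)$.

*Step 1: the joining paths are nearly independent.* The ends have degree at most two in $H$. So we can sum the paths one at a time, with equality in Eq. (8). Equation (7) bounds the effect of deleting the earlier paths, and gives

$$0\le\prod_iG_H(q_i,p_{i+1})-W\lesssim\sum_{i<j}\sum_zG(q_i,z)G(z,p_{i+1})G(q_j,z)G(z,p_{j+1})\prod_{l\ne i,j}G(q_l,p_{l+1}).$$

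Summed against $\omega$, each term becomes two closed chains meeting at $z$. In Fourier space the total is at most

$$\frac CV\sum_{r=1}^{k-1}I_rI_{k-r},\qquad I_r=\sum_\kappa\hat G^{r+1}\hat G_n^{\,r}.$$

The sequence $I_r$ is log-convex, so $I_rI_{k-r}\le I_1I_{k-1}$. Equation (4) gives $I_{k-1}\lesssim n^{k-1}\chi^k$. Since $\hat G_n(\kappa)\lesssim n^{3/4}|\kappa|^{-1/2}$ and $d>9/2$, we also have $I_1\lesssim n\chi^2+n^{3/4}V$. Replacing $W$ by $\prod_iG_H$ thus changes $\mathcal S$ by $O(n^{-1/4}+o(1))(n\chi)^k$.

*Step 2: the segments are separated.* The sum of $\prod_ig(p_i-q_i)G(q_i,p_{i+1})$ over all positions is

$$\sum_\kappa(\hat g\hat G)^k=(1+o(1))(\hat g(0)\chi)^k .$$

By Lemma 5(a), positions with pairwise separated $p_i$ account for a fraction $1-O(\theta)-o(1)$ of it. Since $\hat g(0)\lesssim n$, the other tuples contribute $O(\theta+o(1))(n\chi)^k$ to $\mathcal S$.

*Step 3: separated segments factorize.* By Eq. (7), we have $\omega(\boldsymbol\xi)=(1+o(1))\prod_i\omega(\xi_i)$. Likewise, restoring all segments other than $\xi_i,\xi_{i+1}$ changes $G_H(q_i,p_{i+1})$ by $o(\chi/V)$.

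The Ising weight of $\hat T\setminus\xi^\circ$ differs from that of $T$ only at the sites visited by $\xi$. Multiply the former by the spin at the last port of $\xi$, and average over all spins at those sites. Divide by the corresponding average of the weight of $T$. The quotient $O^+_\xi$ is an odd function of the neighboring spins, bounded in terms of $n$. Define $O^-_\xi$ in the same way, using the first port.

For distant segments $\xi,\xi'$, with $\xi$ ending at $q$ and $\xi'$ starting at $p'$, and for $H'=\hat T\setminus(\xi^\circ\cup\xi'^\circ)$, this construction gives

$$G_{H'}(q,p')=\frac{Z_{\hat T}}{Z_{H'}}\langle O^+_\xi O^-_{\xi'}\rangle .$$

Lemma 5(b) now yields

$$G_H(q_i,p_{i+1})=\big(\alpha_+(\xi_i)\,\alpha_-(\xi_{i+1})+o(1)\big)\chi/V,$$

where $\alpha_\pm(\xi)=\alpha(O_\xi^\pm)Z_{\hat T}/Z_{\hat T\setminus\xi^\circ}$. Define

$$a=\frac1n\sum_{\xi\text{ starting at site }0}\omega(\xi)\alpha_+(\xi)\alpha_-(\xi),$$

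which does not depend on $k$. By translation invariance, the three steps give

$$\mathcal S=(1+O(\theta))(an\chi)^k+O\big(\theta+n^{-1/4}+o(1)\big)(n\chi)^k .$$

Compare this with Eq. (19), and let $n\to\infty$ and $\theta\to0$ slowly with $L$. Equation (12) and Lemma 3 show that $\sum_\gamma\rho(\gamma)|\gamma|^k\asymp\chi^k$. Taking one odd $k$ gives $a\asymp1$. $\square$

*Proof of Theorem 2.* Under condition (16), rescale lengths by $x=|\gamma|/(a\chi)$. By Proposition 6, all moments of the rescaled measure $x^{d+2}\nu$ converge to those of $\frac12x^{d+1}e^{-x}dx$. This gamma measure is determined by its moments. So the rescaled $\nu$ converges on compact subintervals of $(0,\infty)$ to $e^{-x}dx/(2x)$.

Now take any sequence of $(L,K,s)$ with $L^2\ll s\ll\chi(K)$. Fix a large $\Lambda$ and put $u=\Lambda s$. Then condition (16) holds, and eventually $K_u\le K$. Since $s/(a\chi(K_u))\asymp1/\Lambda$,

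$$\nu_{K_u}((s,2s])=\tfrac12\ln2+O(1/\Lambda)+o(1).$$

By Eq. (9), replacing $K_u$ by $K$ multiplies the left side by $1+O(1/\Lambda)+o(1)$. Letting $\Lambda\to\infty$ gives

$$\nu_K((s,2s])\longrightarrow\tfrac12\ln2. \tag{20}$$

The sequence was arbitrary. So for each $\varepsilon$ there is $M$ such that the error in Eq. (20) is at most $\varepsilon\ln2$ whenever $ML^2\le s\le\chi/M$. By Eq. (12), the other dyadic intervals above $L^2$ contribute $O(\ln M)$ in total. Sum over dyadic intervals and apply Lemma 4. $\square$

### D. Probability distribution of the largest loop clusters

The event $N(s)=0$ can be polynomially rare, so an additive Poisson approximation would not suffice. We prove a multiplicative one.

**Lemma 7.** There is $\varepsilon_0>0$ such that, if $L^2\le s\le\chi\le\varepsilon_0V^{1/2}$, then for all $z\in[0,1]$,
$$\ln\mathbb E\,z^{N(s)}=-(1-z)\,\mathbb EN(s)+O(\chi^2/V).$$

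*Proof.* Here $H$ denotes $T$ with some bonds deleted, and $H_D$ further deletes all bonds incident to a set $D$. Put $\Phi_H=\mathbb E_Hz^{N(s)}>0$.

Let $\eta,\eta'$ be independent with law $\mathbb P_H$, and let $D$ be the component of a site $x$ in $\eta\cup\eta'$. Let $\mathcal B$ be the event that $D$ contains a cluster of $\eta$ or of $\eta'$ larger than $s$.

*Step 1: two bounds on $D$.* Condition on such a cluster $\mathcal C$. Either it contains $x$, or $x$ is joined to one of its neighbors within $H_{\mathcal C}$. The nested form of Eq. (11) and Eq. (14) give

$$\mathbb P(\mathcal B)\lesssim\sum_yG(x,y)^2\,\mathbb P_H(\text{the cluster of }y\text{ is larger than }s)\lesssim\chi/V. \tag{21}$$

Next let $\phi,\phi'$ be independent centered Gaussian fields with covariance $G$, and put $Q=\sum_y\phi_y\phi'_y$. For odd $j$, the switching lemma and the Griffiths and Gaussian inequalities give

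$$\mathbb E|D|^j\le\sum_{x_1,\dots,x_j}\langle\sigma_x\sigma_{x_1}\cdots\sigma_{x_j}\rangle^2\le\mathbb E[\phi_x\phi_x'Q^j]=V^{-1}\mathbb EQ^{j+1}.$$

The variable $Q$ is symmetric, and $\mathbb Ee^{hQ}=\prod_\kappa(1-h^2\hat G(\kappa)^2)^{-1/2}$. For $h=V^{-1/2}$ and $\varepsilon_0\le1/2$, Lemma 1 therefore gives

$$\mathbb E\sinh(h|D|)\le V^{-1}\partial_h\mathbb Ee^{hQ}\lesssim h. \tag{22}$$

Set $\delta=C_*\chi/V$. Splitting at $|D|=1/(2d\delta)$ and using Eqs. (21) and (22), we get

$$\mathbb E\big[e^{2d\delta|D|};\mathcal B\big]\le e\,\mathbb P(\mathcal B)+Che^{-h/(4d\delta)}\le\delta/2. \tag{23}$$

Here we first take $C_*$ large, and then $\varepsilon_0$ small so that $h/\delta$ is large.

*Step 2: deleting one bond.* We claim that

$$|\ln\Phi_H-\ln\Phi_{H-f}|\le\delta\quad\text{for all }H\text{ and bonds }f\in H. \tag{24}$$

We use induction on the number of bonds of $H$. Take $x$ to be an end of $f$, and let $\eta_f=\mathbb 1(f\in\eta)$. Given $D$ and both configurations on $D$, the remainders are independent with law $\mathbb P_{H_D}$. Therefore

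$$\operatorname{Cov}_H(\eta_f,z^{N})=\tfrac12\,\mathbb E\Big[(\eta_f-\eta'_f)\big(z^{N(\eta|_D)}-z^{N(\eta'|_D)}\big)\Phi_{H_D}\Big],$$

where $N$ counts clusters larger than $s$. The integrand vanishes outside $\mathcal B$.

We also have $\Phi_H-\Phi_{H-f}=\operatorname{Cov}_H(\eta_f,z^N)/\mathbb P_H(f\notin\eta)$, and the denominator is at least $1/2$. The induction hypothesis gives $\Phi_{H_D}\le e^{2d\delta|D|}\Phi_{H-f}$. So Eq. (23) yields $|\Phi_H/\Phi_{H-f}-1|\le\delta/2$, which proves the claim.

*Step 3: integration.* We have

$$\partial_z\ln\Phi_T=\sum_{|\mathcal C|>s}\mathbb P(\mathcal C\text{ is a cluster})\,\Phi_{T_{\mathcal C}}/\Phi_T .$$

By Eq. (24), the ratio differs from one by at most $2d\delta|\mathcal C|e^{2d\delta|\mathcal C|}$. Counting clusters through their sites and using Eq. (23) gives

$$\partial_z\ln\Phi_T=\mathbb EN(s)+O(\delta^2V).$$

Integrate from $z$ to $1$. $\square$

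*Proof of Theorem 3.* The upper tail was proved in Sec. III A. Suppose first that $\chi\le\varepsilon_0V^{1/2}$. For $0<z<1$,

$$\mathbb P(N(s)=0)\le\mathbb P(F_k\le s)\le z^{-k}\,\mathbb Ez^{N(s)} .$$

Lemma 7 and Theorem 2 give both bounds when $z$ is small enough.

Otherwise choose $K'=K_u$ with $u=cV^{1/2}$, where $c$ is small enough that $\chi(K')\le\varepsilon_0V^{1/2}$. Then $\chi(K')\asymp\chi(K)$ and $|K-K'|\lesssim V^{-1/2}$.

The second derivative of $\ln Z$ in $\ln t$ is $\operatorname{Var}|\eta|$. By Eq. (10), applied with a larger $\lambda$, each of $\mathbb P_K$ and $\mathbb P_{K'}$ has a density with respect to the other whose $j$th moment is bounded, for every fixed $j$. Hölder's inequality gives, for every event $\mathcal E$,

$$\mathbb P_K(\mathcal E)\lesssim\mathbb P_{K'}(\mathcal E)^{1-1/j},\qquad\mathbb P_{K'}(\mathcal E)\lesssim\mathbb P_K(\mathcal E)^{1-1/j}. \tag{25}$$

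Taking $j$ large transfers both bounds for $s\le\chi(K')$. For $\chi(K')\le s\le\chi(K)$ they follow by monotonicity in $s$. $\square$

It remains to justify the third row of Table I. At $K'$, Lemma 7 and Chernoff's bound show that $N(L^2)\ge(d/4-1-\varepsilon)\ln L$ with probability tending to one. Equation (25) extends this to the whole critical window. The mean of $N(L^2)$ is $(d/4-1+o(1))\ln L$ by Theorem 2, so convergence in probability follows.

## IV. Discussion

The loop Ising model on the torus has two length scales, $L^2$ and $\chi$, in every dimension $d\ge5$. Below $L^2$, the cluster sizes have the Gaussian Fisher exponent $1+d/2$. Between the two scales, the mean number of clusters is asymptotically $1/2$ per unit of $\ln s$, as on the complete graph. The nonuniversal constant $a$ of Proposition 6 only rescales the cutoff, which is why it drops out of the amplitude. The same $1/2$ fixes both the number of large clusters and the exponent of the vanishing sector. No exponent changes form at $d=6$, which confirms for the cluster sizes the single upper critical dimension proposed in [2].

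Some claims of [2] are not settled here. We have not treated the unwrapped radii of gyration or the transformation to Fortuin–Kasteleyn clusters. The probability of the vanishing sector is determined up to a factor $L^{o(1)}$; by Lemma 7, removing this factor just below $K_c$ requires a summable error in Eq. (20). Finally, we have not identified the limiting law of $F_1/L^{d/2}$. At that scale the interaction between cycles, of order $\chi^2/V$, is no longer small.
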